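\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\makeatletter\@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def \Q {\mathbb{Q}}
\def \P {\mathbb{P}}
\def \Z {\mathbb{Z}}
\def \C {\mathbb{C}}
\def \R {\mathbb{R}}
\def \F {\mathbb{F}}
\def \CH {\mathrm{CH}}
\def \Pic {\mathrm{Pic}}
\def \id {\mathrm{id}}
\def \eps {\varepsilon}
\def \ge {\geqslant}
\def \le {\leqslant}

\title[A sextic double solid with a decomposition of the diagonal]
{A birationally superrigid Fano threefold with a decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

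\begin{document}

\begin{abstract}
We prove that the smooth sextic double solid
$w^2=x_0^6+x_0y_0^5+x_1^6+x_1y_1^5$ has an integral Chow decomposition of the
diagonal. Thus a smooth Fano threefold can be both birationally superrigid and
universally $\CH_0$-trivial. We also construct smooth quartic threefolds whose
torsion order divides~$3$.
\end{abstract}

\maketitle

\section{Introduction}

The strongest known form of irrationality for a Fano variety is birational
superrigidity: every birational map to a Mori fibre space is an isomorphism. It
holds for all smooth quartic threefolds (see~\cite{IskovskikhManin}) and for all
smooth \emph{sextic double solids}, i.\,e. double covers of $\P^3$ branched over
a smooth sextic surface (see~\cite{Iskovskikh}). Nodal members of these families
remain birationally rigid as long as they are $\Q$-factorial
(see~\cite{Mella}, \cite{CheltsovPark}), which is the case when there are few
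nodes (see~\cite{Shramov}, \cite{CheltsovPark}). These results apply to each
individual variety, but say nothing about stable rationality. Stable
irrationality is known for \emph{very general} quartic threefolds
(see~\cite{CTP}) and sextic double solids (see~\cite{Beauville}). Following
C.\,Voisin~\cite{Voisin15}, it is proved by showing that they have no
decomposition of the diagonal. So it is natural to ask whether this obstruction,
like superrigidity, is present on every smooth member.

A smooth projective variety $V$ has \emph{a decomposition of the diagonal} if
$$\Delta_V=V\times v+B$$
in the integral Chow group of $V\times V$, where $v$ is a point and the cycle $B$
does not dominate the first factor. This happens if and only if $V$ is
\emph{universally $\CH_0$-trivial}: for every field $F\supset\C$ the Chow group
$A_0(V_F)$ of zero-cycles of degree $0$ vanishes (see~\cite[Lemma~1.3]{ACP}). The
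\emph{torsion order} of a Fano variety $V$ is the least positive integer that
kills all the groups $A_0(V_F)$. It equals $1$ for stably rational varieties.

A very general member of any family of irrational smooth Fano threefolds is
stably irrational (see~\cite{HassettTschinkel}, \cite{EGS}), but special members
may behave differently. Smooth cubic threefolds with a decomposition of the
diagonal were found in~\cite{Voisin17}, \cite{CT} and~\cite{YYZ}, and stably
rational ones in~\cite{TZ}. Fermat hypersurfaces of prime degree $d$ and
dimension at least $\max(2,2d-4)$ have a decomposition of the diagonal
by~\cite{FL}. All these examples are far from birationally rigid.

Our main result is the following.

\begin{theorem}\label{maintheorem}
The smooth sextic double solid $X\subset\P(1,1,1,1,3)$ given by
$$w^2=x_0^6+x_0y_0^5+x_1^6+x_1y_1^5$$
has a decomposition of the diagonal.
\end{theorem}

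As far as we know, this is the first smooth birationally superrigid Fano variety
shown to have this property. It follows that unramified cohomology and
specialization of the decomposition of the diagonal cannot prove that every
smooth sextic double solid is stably irrational. By~\cite{Voisin15}
and~\cite{Voisin17} there is also a consequence for the intermediate Jacobian
$(J,\theta)$ of $X$, which has dimension $52$.

\begin{corollary}
The minimal class $\theta^{51}/51!$ on $J$ is algebraic, and $J\times X$ carries
a universal cycle of codimension $2$.
\end{corollary}

For quartics we get only a partial result. The torsion order of a smooth quartic
threefold divides $4!$ by a theorem of Roitman (see~\cite{CL}), and it is even
for a very general one by~\cite{CTP}. We show that this $2$-primary obstruction
can vanish.

\begin{theorem}\label{theorem:quartic}
Let $a,b\in\C$ be such that the quartic threefold
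$$x_0y_0^3+x_1y_1^3+z(x_0^3+x_1^3)+z^4+az^2x_0x_1+bx_0^2x_1^2=0$$
is smooth (this holds for general $a$ and $b$). Then its torsion order
divides~$3$.
\end{theorem}

We work at one prime at a time and reduce the question to quotients by finite
groups. This method is due to H.\,Inose and M.\,Mizukami~\cite{InoseMizukami},
and was applied to universal $\CH_0$-triviality in~\cite{FL}; the necessary facts
are in section~\ref{section:cycles}. In our case it leaves some threefolds of the
form $(S\times D)/\mu_n$, where $S$ is a K3 surface and $D$ is a curve. They are
treated in section~\ref{section:surfaces} by two further arguments. The first
replaces a rational elliptic surface by a Halphen surface, and gives a
unirational parametrization of degree $n^2$
(Corollary~\ref{corollary:unirational}). The second changes the action of $\mu_n$
on $S$ without changing its action on zero-cycles
(Lemma~\ref{lemma:second-action}). Both were suggested by the K3 surfaces that
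S.\,Kond\=o~\cite{Kondo} obtained as quotients of products of curves by $\mu_5$.
Theorem~\ref{maintheorem} is proved in section~\ref{section:diagonal}, and
Theorem~\ref{theorem:quartic} in section~\ref{section:quartics}.

Varieties are complex and irreducible unless another ground field is indicated.
Root lattices are negative definite.

\section{Auxiliary statements about zero-cycles}\label{section:cycles}

Let $p$ be a prime and $F\supset\C$ a field. For a variety $V$ with a smooth
projective model $\tilde V$ put $A(V)=A_0(\tilde V_F)\otimes\Z_{(p)}$. We say
that $V$ is \emph{$p$-trivial} if $A(V)=0$ for every $F$. A smooth projective
variety has a decomposition of the diagonal if and only if it is $p$-trivial for
all $p$.

A zero-cycle on $\tilde V_F$ can be moved into any dense open subset. The closure
of the graph of a dominant rational map $\phi$ defines a homomorphism $\phi_*$ of
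Chow groups of zero-cycles, and also $\phi^*$ if $\phi$ is generically finite. On
cycles supported in a small enough open subset these are the usual image and
preimage. Hence $A(V)$ does not depend on the model, birational automorphisms act
on it, and rational varieties are $p$-trivial. Moreover, $\phi_*\phi^*=\deg\phi$.
If $\phi$ is the quotient map by a finite group $\Gamma$ of birational
automorphisms, then $\phi^*\phi_*$ is the action of
$N_\Gamma=\sum_{g\in\Gamma}g$. These formulas give

\begin{lemma}\label{lemma:basic}
(i) If $V'$ is $p$-trivial and $V'\dasharrow V$ is a dominant map of finite
degree prime to $p$, then $V$ is $p$-trivial.

(ii) If $V/\Gamma$ is $p$-trivial, then $N_\Gamma$ kills $A(V)$ for every $F$.
The converse holds if $p$ does not divide $|\Gamma|$.
\end{lemma}

\begin{lemma}[{cf.~\cite[Section~4]{FL}}]\label{lemma:fibration}
Let $\phi:V\dasharrow B$ be a dominant map to a rational variety. Assume that its
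generic fibre becomes a rational variety over an extension of $\C(B)$ of degree
$d$ prime to $p$. Then $V$ is $p$-trivial.
\end{lemma}
\begin{proof}
Let $g:B'\dasharrow B$ correspond to this extension, and let
$\phi':V'\dasharrow B'$ and $h:V'\dasharrow V$ be obtained by base change. Since
$V'$ is birational to $B'\times\P^k$ over $B'$, the map $\phi'_*$ is an
isomorphism. For $z\in A(V)$ we have $\phi'_*h^*z=g^*\phi_*z=0$. Thus $h^*z=0$,
and $dz=h_*h^*z=0$.
\end{proof}

\begin{lemma}[cf.~\cite{InoseMizukami}]\label{lemma:partition}
Let $\Gamma$ be a group of birational automorphisms of $V$. Assume that either
$\Gamma\simeq\mu_\ell\times\mu_\ell$ for a prime $\ell$, or
$\Gamma\simeq\mathfrak{S}_3$ and $\ell=3$. If $p\neq\ell$ and $V/H$ is
$p$-trivial for every subgroup $H\subset\Gamma$ of prime order, then $V$ is
$p$-trivial.
\end{lemma}
\begin{proof}
There are $\ell+1$ such subgroups, and every nontrivial element lies in exactly
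one of them. So $\sum_H N_H=\ell+N_\Gamma$ in $\Z[\Gamma]$. Each $N_H$ kills
$A(V)$, and so does its multiple $N_\Gamma$. Hence $\ell$ kills $A(V)$.
\end{proof}

The \emph{$q$-rank} of a lattice is the maximal rank of a sublattice whose
discriminant is not divisible by the prime $q$.

\begin{theorem}[{see~\cite[Theorem~6.5]{Huybrechts-Chow}
and~\cite{Huybrechts-symplectic}}]\label{theorem:Huybrechts}
Let $S$ be a projective K3 surface such that $\Pic(S)$ has $2$-rank at least $4$
and $3$-rank at least $3$. Then every symplectic automorphism of $S$, of finite
or infinite order, acts trivially on $\CH_0(S)$.
\end{theorem}

\begin{corollary}\label{corollary:symplectic}
Let $\psi$ be a symplectic automorphism of such a surface $S$, and let $D$ be a
smooth projective curve. Then $\psi\times\id$ acts trivially on
$\CH_0((S\times D)_F)$ for every field $F\supset\C$.
\end{corollary}
\begin{proof}
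Let $\gamma\in\CH^2(S\times S)$ be the graph of $\psi$ minus the diagonal. By
Theorem~\ref{theorem:Huybrechts} and the Bloch--Srinivas argument~\cite{BS}, a
positive multiple $k\gamma$ is supported on $C\times S$ for some, possibly
reducible, curve $C\subset S$. For the normalization $C'$ of a component of $C$
we have $\Pic(C'\times S)=\Pic(C')\oplus\Pic(S)$. Therefore
$$k\gamma=z\times S+\alpha,$$
where $z\in\CH_0(S)$ and $\alpha\in\Pic(S)\otimes\Pic(S)$.

Compare the K\"unneth components of the cohomology classes. We find that
$\deg z=0$, so $z=kz'$ because $A_0(S)$ is divisible. We also find that
$\alpha=k\alpha'$ with $\alpha'\in\Pic(S)\otimes\Pic(S)$, because $\Pic(S)$ is
primitive in $H^2(S,\Z)$. By the Merkurjev--Suslin theorem the torsion of
$\CH^2(S\times S)$ embeds into $H^3(S\times S,\Q/\Z)=0$ (see~\cite{CTSS}). Hence
$\gamma=z'\times S+\alpha'$. So the correspondence $\gamma\times\Delta_D$ is
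supported over a proper closed subset of the source $S\times D$, and it kills all
zero-cycles over any field.
\end{proof}

\section{Auxiliary statements about elliptic surfaces}\label{section:surfaces}

All elliptic surfaces below are relatively minimal over $\P^1$. We
use~\cite{SchuettShioda} for their basic properties, and~\cite{Huybrechts-book}
for those of K3 surfaces.

Let $n=2m+1$ be $3$ or $5$. For an elliptic surface $R$ with a coordinate $T$ on
the base, let $V_n(R)$ be a threefold with function field $\C(R)(\tau,\rho)$,
where $\tau$ is transcendental over $\C(R)$ and
\begin{equation}\label{equation:V}
T=\big(\tau(1-\tau)\big)^m\rho^n.
\end{equation}
We call $R$ \emph{$n$-admissible} if it is rational, has a section, has a smooth
fibre at $T=0$, and its fibre at $T=\infty$ is of type $\mathrm{I}_2^*$ or
$\mathrm{I}_3^*$ when $n=3$, and of type $\mathrm{III}^*$ when $n=5$.

\begin{theorem}[{see~\cite[Chapter~V, \S4 and \S6]{CossecDolgachev}}]
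\label{theorem:Halphen}
Let $R$ be a rational elliptic surface with a section and a smooth fibre at
$T=0$. There is a projective elliptic surface $H$ with Jacobian fibration $R$
whose only multiple fibre is a fibre $nf$ of multiplicity $n$ at $T=0$. The
surface $H$ is rational, $K_H=-f$, and the other fibres of $H$ have the same
types as those of $R$.
\end{theorem}

Such a surface $H$ is called a Halphen surface of index $n$.

\begin{lemma}\label{lemma:conic-bundle}
Assume that $R$ is $n$-admissible. Then $H$ has a conic bundle structure for
which three components of the fibre at $T=\infty$, of multiplicities $m+1$, $m+1$
and $2m$, are sections, and the other components are vertical.
\end{lemma}
\begin{proof}
We first find the class of a conic. The lattice $\Pic(H)$ is unimodular of rank
$10$, the class $f$ is primitive, and $f^\perp/\Z f\simeq E_8$. Let
$\Theta_0,\ldots,\Theta_r$ be the components of the fibre at $\infty$, with
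$\Theta_0$ of multiplicity~$1$. The classes $\Theta_1,\ldots,\Theta_r$ span
$D_6$, $D_7$ or $E_7$. These lattices have no proper even overlattices, so
$f,\Theta_1,\ldots,\Theta_r$ form a basis of a primitive sublattice of $\Pic(H)$.
Hence there is a class $e$ with $e\cdot f=1$ and $e\cdot\Theta_i=0$ for $i\ge 1$.
Since $e^2\equiv e\cdot K_H \pmod 2$, we may add a multiple of $f$ to get
$e^2=-1$. Then $\Lambda=\langle e,f\rangle^\perp$ is isomorphic to $E_8$ and
contains $\Theta_1,\ldots,\Theta_r$.

Realize $\Lambda$ in $\R^8$, with $\eps_i\cdot\eps_j=-\delta_{ij}$, as the set of
vectors in $\Z^8\cup(\Z+\frac12)^8$ with even sum of coordinates. Sublattices of
types $D_6$, $D_7$ and $E_7$ in $E_8$ are unique up to isometry of $E_8$
(see~\cite{OguisoShioda}). So for $n=3$ we may assume that
$\Theta_i=\eps_i-\eps_{i+1}$ for $1\le i<r$ and $\Theta_r=\eps_{r-1}+\eps_r$. In
this case put
$$\lambda=-(3,3,2,1,0,0,0,1),\qquad I=\{2,3,4\}.$$
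For $n=5$ we may assume that
$\Theta_1=\frac12(\eps_1-\eps_2-\ldots-\eps_7+\eps_8)$, $\Theta_2=\eps_1+\eps_2$,
and $\Theta_i=\eps_{i-1}-\eps_{i-2}$ for $3\le i\le 7$. In this case put
$$\lambda=-\tfrac12(-1,1,3,5,5,5,-9,11),\qquad I=\{3,4,5\}.$$
In both cases $\lambda\in\Lambda$, and for $i\ge1$ the product
$\lambda\cdot\Theta_i$ is $1$ if $i\in I$ and $0$ otherwise. The components
indexed by $I$ have multiplicities $2,2,2$ and $3,4,3$ respectively, with sum
$2n$. The square $\lambda^2$ is $-24$ or $-72$, so the class
$$G=2e+\big(1-\lambda^2/4\big)f+\lambda$$
is integral. It satisfies
\begin{equation}\label{equation:G}
G^2=0,\quad G\cdot f=2,\quad G\cdot\Theta_i=1\ \ (i\in I),\quad
G\cdot\Theta_i=0\ \ (i\notin I),
\end{equation}
where the case $i=0$ follows because the whole fibre has class $nf$.

By Riemann--Roch every class satisfying~\eqref{equation:G} has $h^0\ge 2$. Choose
such a class $G$ of minimal degree with respect to an ample divisor. We claim
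that it is nef. Since $-K_H$ is nef, it suffices to test $(-2)$-curves and
$(-1)$-curves. If $G\cdot C<0$ for a $(-2)$-curve $C$, then $C$ lies in a fibre
other than the one at $\infty$. The reflection in $C$
preserves~\eqref{equation:G} and lowers the degree, which is impossible. If
$G\cdot C=-k<0$ for a $(-1)$-curve $C$, then
$$(G-kC)^2=k^2,\qquad (f+C)^2=1,\qquad (G-kC)\cdot(f+C)=2-k.$$
The Hodge index theorem gives $k=1$ and $G=f+2C$. Then all the numbers
$G\cdot\Theta_i$ are even, which is again impossible.

A nef class on a rational surface with $G^2=0$ and $K_H\cdot G=-2$ is the class
of a fibre of a conic bundle. By~\eqref{equation:G} this conic bundle is the
required one.
\end{proof}

\begin{corollary}\label{corollary:unirational}
If $R$ is $n$-admissible, then there is a dominant map $\P^3\dasharrow V_n(R)$ of
degree $n^2$. In particular, $V_n(R)$ is $p$-trivial for all $p\neq n$.
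\end{corollary}
\begin{proof}
A $(-1)$-curve on $H$ cuts out a divisor $M$ of degree $n$ on the generic fibre
of the elliptic fibration. The map $P\mapsto nP-M$ from this fibre to its
Jacobian has degree $n^2$. It gives a map $V_n(H)\dasharrow V_n(R)$ of degree
$n^2$, so it is enough to show that $V_n(H)$ is rational.

By Lemma~\ref{lemma:conic-bundle} we have $\C(H)=\C(\eta,\xi)$, where $\eta$ is a
coordinate on the base of the conic bundle, and the three sections are $\xi=0$,
$\xi=1$ and $\xi=\infty$. The divisor of zeros of $T$ is $nf$. Hence
$$T=\frac{\kappa\, q(\xi)^n}{\big(\xi(1-\xi)\big)^{m+1}}$$
for some $\kappa\in\C(\eta)^*$ and $q\in\C(\eta)[\xi]$. The element
$\big(T/(\tau(1-\tau))^m\big)^{-2}$ coincides, up to an $n$-th power, with
$\xi(1-\xi)/(\kappa^2\tau(1-\tau))$. Thus the function field of $V_n(H)$ is
generated by $\eta$, $\xi$, $\tau$ and an element $\nu$ such that
$$\xi(1-\xi)=\kappa^2\nu^n\,\tau(1-\tau).$$
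This is a smooth conic over $\C(\eta,\nu)$ with the rational point $\xi=\tau=0$.
\end{proof}

We also need one surface that is not admissible. The curve
\begin{equation}\label{equation:genus2}
w^2=x^6+Tx^3+1
\end{equation}
over $\C(T)$ has an involution $\iota:(x,w)\mapsto(1/x,w/x^3)$. In the invariants
$\xi=x+1/x$ and $w'=w(x+1)/x^2$ the quotient is $w'^2=(\xi+2)(\xi^3-3\xi+T)$. The
substitution $\mathsf{x}=(T-2)/(\xi+2)$, $\mathsf{y}=(T-2)w'/(\xi+2)^2$ turns it
into
$$\mathsf{y}^2=\mathsf{x}^3+(3\mathsf{x}-T+2)^2.$$
Let $R_0$ be the corresponding elliptic surface. Its discriminant is proportional
to $(T-2)^3(T+2)$.

Let $S$ be the elliptic surface obtained from $R_0$ by the base change $T=t^5$.
It is a K3 surface with five fibres $\mathrm{I}_3$, five fibres $\mathrm{I}_1$,
and a fibre $\mathrm{IV}$ at infinity. Fix a primitive fifth root of unity
$\zeta$, and let $\sigma$ be the automorphism $t\mapsto\zeta t$ of $S$. It
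multiplies the regular $2$-form $\omega=dt\wedge d\xi/w'$ by $\zeta$.

\begin{lemma}\label{lemma:Picard}
The lattice $\Pic(S)$ has rank $14$ and discriminant group $(\Z/3)^4$. The
automorphism $\sigma$ acts on this group with order $5$.
\end{lemma}
\begin{proof}
The zero section and the components of fibres span the lattice
$U\oplus A_2^{\oplus 6}$ of rank $14$, where $U$ is the hyperbolic plane. Let us
show that the transcendental lattice $L$ of $S$ has rank at least $8$.

The surface $\Sigma$ given by $w^2=x^6+t^5x^3+1$ has a map
$\pi:\Sigma\dasharrow S$ of degree $2$ with covering involution $\iota$. It also
has an automorphism $g:(x,t)\mapsto(-\epsilon x,-t)$, where $\epsilon$ is a
primitive cube root of unity. Put $\Omega=dt\wedge dx/w$. Then
$\pi^*\omega=(x-1)\Omega$, $\iota^*\Omega=-x\Omega$ and
$g^*\Omega=\epsilon\Omega$, so that
$$(1+\iota^*)g^*\pi^*\omega=(\epsilon-\epsilon^2)\pi^*\omega.$$
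Thus the correspondence $\pi_*g^*\pi^*$ multiplies $\omega$ by $\sqrt{-3}$. The
endomorphisms of the Hodge structure $L\otimes\Q$ form a field, which embeds into
$\C$ by its action on $\omega$ (see~\cite[Chapter~3]{Huybrechts-book}). It
contains $\Q(\zeta,\sqrt{-3})$, so $L$ has rank at least $8$.

Hence $\Pic(S)$ has rank $14$, and the Mordell--Weil group is finite. It embeds
into the group $\Z/3$ of components of the additive fibre, and contains the point
$(0,t^5-2)$ of order $3$. So $U\oplus A_2^{\oplus 6}$ has index $3$ in $\Pic(S)$.
The discriminant group of $\Pic(S)$ is then a subquotient of $(\Z/3)^6$ of order
$3^4$. It is equivariantly isomorphic to $L^*/L$, and $1+\sigma+\ldots+\sigma^4$
kills $L$. Therefore $\sigma$ acts on it nontrivially.
\end{proof}

\begin{lemma}\label{lemma:second-action}
There is an automorphism $\sigma'$ of $S$ of order $5$ with
$\sigma'^*\omega=\zeta\omega$ and the following property. The surface $S$ is
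obtained from a $5$-admissible elliptic surface $R'$ by a base change $T'=t'^5$,
and $\sigma'$ is the covering transformation $t'\mapsto\zeta t'$.
\end{lemma}
\begin{proof}
We construct first an isometry, then an automorphism, and then the surface $R'$.

Let $\gamma^2=-10$, and let $\varpi\in E_7^*$ have square $-3/2$. Adjoining
$\varpi+\gamma/2$ to $E_7\oplus\Z\gamma$ gives an even lattice $K$ of rank $8$
and discriminant~$5$. Let $A_4(3)$ be the lattice $A_4$ with the form multiplied
by $3$, and let $\varpi'$ be the first fundamental weight of $A_4$; its square in
$A_4(3)\otimes\Q$ is $-12/5$. The vector $\varpi'+2\gamma/5$ has square $-4$ and
integral products with $K\oplus A_4(3)$. Adjoining it to
$U\oplus K\oplus A_4(3)$ gives an even lattice $N$ of signature $(1,13)$ with
discriminant group $\frac13A_4/A_4\simeq(\Z/3)^4$.

A Coxeter element of $A_4$ acts trivially on $A_4^*/A_4$. So it extends to an
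isometry of $N$ of order $5$. Its invariant lattice is $U\oplus K$, the
orthogonal complement of the latter is $A_4(3)$, and its action on the
discriminant group is nontrivial.

A nondegenerate quadratic form on $(\Z/3)^4$ is determined by its signature
modulo $8$. So by Lemma~\ref{lemma:Picard} and~\cite[Theorem~1.14.2]{Nikulin} we
have $N\simeq\Pic(S)$, and every isometry of the discriminant form lifts to $N$.
The order of $\mathrm{GL}_4(\F_3)$ is not divisible by $25$. By Sylow's theorem,
all subgroups of order $5$ in the orthogonal group of the discriminant form are
therefore conjugate. Hence, after replacing our isometry by a power, we can
identify $N$ with $\Pic(S)$ so that the resulting isometry $g$ acts on the
discriminant group as $\sigma^*$ does.

Let $f,o$ be a basis of $U$ with $f^2=0$ and $f\cdot o=1$. Since $A_4(3)$
contains no vectors of square $-2$, there is a $g$-invariant class $h$ with
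$h^2>0$ and $h\cdot f>0$ that lies in the interior of a Weyl chamber. The
isotropic class $f$ lies in the closure of some chamber, and two chambers are
separated by finitely many walls. So, moving $h$ along the segment towards $f$,
we may assume that $f$ lies in the closure of the chamber of $h$. Now change the
identification $N\simeq\Pic(S)$ by a sign and an element of the Weyl group, so
that $h$ becomes ample and $f$ nef. This does not change the action of $g$ on the
discriminant group.

The isometries $g$ of $\Pic(S)$ and $\sigma^*$ of the transcendental lattice glue
to a Hodge isometry of $H^2(S,\Z)$ fixing $h$. By the Torelli theorem it comes
from an automorphism $\sigma'$ of order $5$, and $\sigma'^*\omega=\zeta\omega$.

The class $f$ defines a $\sigma'$-invariant elliptic fibration. On its generic
fibre the class $o$ is represented by a unique rational point, which gives an
invariant section. An elliptic curve has no automorphisms of order $5$ fixing a
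point. So $\sigma'$ acts nontrivially on the base and preserves exactly two
fibres. It also preserves each of their components, since the Dynkin diagrams
have no symmetries of order $5$. Thus the orthogonal sum of the root lattices of
these two fibres embeds into $(\Z f\oplus K)/\Z f=K$.

The root sublattice of $f^\perp/\Z f$ is the sum of the root lattices of all
fibres. So $E_7\subset K$ lies in the root lattice of one fibre, which must be
invariant. As $K$ does not contain $E_8$, this fibre has type $\mathrm{III}^*$.
The orthogonal complement of $E_7$ in $K$ is $\Z\gamma$, so the other invariant
fibre is irreducible. Choose a coordinate $t'$ on the base so that these two
fibres lie over $\infty$ and $0$ respectively.

The fibration descends to an elliptic surface $R'$ with a section over the line
with coordinate $T'=t'^5$. This surface has a singular fibre, and $p_g(R')=0$
because $\omega$ is not invariant. So $R'$ is rational and has Euler number $12$.
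A totally ramified base change of degree $5$ takes $\mathrm{I}_k$ to
$\mathrm{I}_{5k}$ and $\mathrm{I}_k^*$ to $\mathrm{I}_{5k}^*$. It interchanges
$\mathrm{II}$ with $\mathrm{II}^*$ and $\mathrm{IV}$ with $\mathrm{IV}^*$, and
preserves $\mathrm{III}$ and $\mathrm{III}^*$. Hence the fibre of $R'$ at
$\infty$ has type $\mathrm{III}^*$, and the fibre at $0$ is smooth or of type
$\mathrm{II}^*$. The last case is excluded by the Euler number, so $R'$ is
$5$-admissible.

Finally, near $t'=0$ the form $\omega$ is the product of $dt'$ and a nowhere
vanishing relative differential, and $\sigma'$ fixes the fibre $t'=0$ pointwise.
Hence $\sigma'$ multiplies $t'$ and $\omega$ by the same number $\zeta$.
\end{proof}

\begin{corollary}\label{corollary:R0}
The threefold $V_5(R_0)$ is $p$-trivial for all $p\neq5$.
\end{corollary}
\begin{proof}
Let $D$ be the smooth projective model of the curve $d^5=\tau^2(1-\tau)^2$, with
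the automorphism $\delta:d\mapsto\zeta d$. Setting $\rho=t/d$ shows that
$V_5(R_0)$ is birational to $(S\times D)/\langle\sigma\times\delta\rangle$. In
the same way $V_5(R')$ is birational to
$(S\times D)/\langle\sigma'\times\delta\rangle$.

The automorphism $\sigma'\sigma^{-1}$ is symplectic. By Lemma~\ref{lemma:Picard}
the lattice $\Pic(S)$ has $2$-rank $14$ and $3$-rank $10$. So by
Corollary~\ref{corollary:symplectic} the automorphisms $\sigma\times\delta$ and
$\sigma'\times\delta$ act in the same way on $A(S\times D)$. By
Lemma~\ref{lemma:basic}(ii), one of the two quotients is $p$-trivial if and only
if the other is. It remains to apply Corollary~\ref{corollary:unirational}
to~$R'$.
\end{proof}

\section{Decomposition of the diagonal}\label{section:diagonal}

In this section $X$ is the threefold of Theorem~\ref{maintheorem}. It is smooth
because the binary form $x^6+xy^5$ has no multiple factors. Put $x_1=1$, $x=x_0$
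and $u_i=y_i/x_i$. The equation of $X$ becomes
\begin{equation}\label{equation:X}
w^2=x^6(s_0+1)+s_1+1,\qquad\text{where } s_i=u_i^5.
\end{equation}
The involution
\begin{equation}\label{equation:swap}
(x,w,u_0,u_1)\mapsto(1/x,\,w/x^3,\,u_1,\,u_0)
\end{equation}
preserves this equation.

\begin{lemma}\label{lemma:large-p}
The threefold $X$ is $p$-trivial for all $p\ge5$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemma:partition} to the group $\mu_2\times\mu_2$ that changes
the signs of $x$ and $w$. The quotient by $w\mapsto-w$ is rational. The other two
involutions are conjugate by~\eqref{equation:swap}, and the quotient by
$x\mapsto-x$ is
$$w^2=\xi^3(u_0^5+1)+u_1^5+1.$$
View it as a surface over $\C(u_0)$. After adjoining a cube root of $u_0^5+1$ it
becomes the constant surface $w^2=\xi^3+u_1^5+1$, which is a rational elliptic
surface. So Lemma~\ref{lemma:fibration} applies.
\end{proof}

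For $p=2$ and $p=3$ we use the group $\mu_5\times\mu_5$ acting on $u_0$ and
$u_1$. Its field of invariants is $\C(x,w,s_0,s_1)$. The function fields of the
quotients by the six subgroups of order $5$ are obtained by adjoining a fifth
root $r$ of one of the elements
\begin{equation}\label{equation:six}
s_0,\quad s_1,\quad s_1/s_0,\quad s_1/s_0^2,\quad s_0/s_1^2,\quad s_0s_1.
\end{equation}
In the first three cases, eliminating one of the $s_i$ leaves an
equation~\eqref{equation:X} that is linear in the other. So these quotients are
rational. The next two are interchanged by~\eqref{equation:swap}. Let $Y$ and $Z$
be the quotients that correspond to $s_1/s_0^2$ and $s_0s_1$.

\begin{lemma}\label{lemma:Y}
The threefold $Y$ is $2$-trivial and $3$-trivial.
\end{lemma}
\begin{proof}
The equation of $Y$ is
$$w^2=r^5s_0^2+x^6(s_0+1)+1.$$
It defines a smooth conic over $\C(x,r)$, so $Y$ is $3$-trivial by
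Lemma~\ref{lemma:fibration}.

Now let $p=2$. Let $g$ multiply $x$ by a primitive cube root of unity, and put
$v=x^3$. The quotient $Y_0=Y/\langle g\rangle$ has function field
$\C(v,w,s_0,r)$. In terms of $k=w-v$, $l=v^2s_0$ and $r'=r/v$ its equation is
$$k^2+2kv=r'^5l^2v+l+1.$$
This is linear in $v$. So $Y_0$ is rational, and $1+g+g^2$ kills $A(Y)$. It
remains to show that $g$ acts trivially on $A(Y)$.

Put
$$\lambda=\frac{v}{w-1},\qquad \alpha=\lambda^2s_0,\qquad
\beta=\frac{s_1}{(w-1)^2},\qquad\gamma=-\frac{2}{w-1}.$$
Then $v=-2\lambda/\gamma$, and the equations of $Y_0$ become
$$\alpha+\beta+\gamma=1-\lambda^2,\qquad
r^5=\frac{4\lambda^4\beta}{\alpha^2\gamma^2}.$$
The element $\nu=r^2\alpha\gamma/\beta$ generates the same extension of
$\C(\lambda,\alpha,\gamma)$ as $r$, and $\nu^5=16\lambda^8\alpha\gamma/\beta^3$.
Hence the generic fibre of the map $(\lambda,\nu):Y_0\dasharrow\mathbb{A}^2$ is
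birational to the plane cubic $E$ with affine equation
$$16\lambda^8\alpha\gamma=\nu^5(1-\lambda^2-\alpha-\gamma)^3.$$
In suitable homogeneous coordinates this is $z_1z_2z_3=c(z_1+z_2+z_3)^3$ with
$c\notin\C$, so $E$ is smooth. The line $\gamma=0$ and the line at infinity are
inflectional tangents of $E$ at distinct points $P$ and $P'$. The divisor of $v$
is $3(P'-P)$. Therefore $x^3=v$ defines a geometrically connected \'etale cover
of $E$. So the generic fibre of $(\lambda,\nu):Y\dasharrow\mathbb{A}^2$ is a
curve of genus one, on which $g$ acts as a translation of order $3$.

Take a smooth projective model of $Y$ on which $g$ and this fibration are
regular. Any zero-cycle over $F$ is equivalent to a combination of closed points
$y$ lying in smooth fibres on which $g$ is such a translation. The divisor
$3(g(y)-y)$ on the fibre is geometrically principal, and hence principal. Thus
$3(g-1)$ kills $A(Y)$, and $g$ acts trivially on $A(Y)$.
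\end{proof}

\begin{lemma}\label{lemma:Z}
The threefold $Z$ is $2$-trivial and $3$-trivial.
\end{lemma}
\begin{proof}
Put $T=(w^2-x^6-1)/x^3$. By~\eqref{equation:X} we can write $s_1=x^3T\tau$ and
$s_0=x^{-3}T(1-\tau)$. Then $\C(x,w,s_0,s_1)=\C(x,w,\tau)$ and
$s_0s_1=T^2\tau(1-\tau)$. The cube of this element equals $T/(\tau(1-\tau))^2$ up
to a fifth power. So $Z$ is birational to the threefold
\begin{equation}\label{equation:Z}
w^2=x^6+\tau^2(1-\tau)^2\rho^5x^3+1.
\end{equation}
Let $\iota$ act on it by $(x,w)\mapsto(1/x,w/x^3)$, fixing $\tau$ and $\rho$.

For $p=2$ apply Lemma~\ref{lemma:partition} to the group $\mathfrak{S}_3$
generated by $\iota$ and by the action of $\mu_3$ on $x$. The quotient by $\mu_3$
is the conic $w^2=v^2+\tau^2(1-\tau)^2\rho^5v+1$ over $\C(\tau,\rho)$. It has a
point, so this quotient is rational. The three involutions are conjugate.
Comparing~\eqref{equation:Z} with~\eqref{equation:V} and~\eqref{equation:genus2},
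we see that $Z/\langle\iota\rangle$ is birational to $V_5(R_0)$. It is
$2$-trivial by Corollary~\ref{corollary:R0}.

For $p=3$ apply Lemma~\ref{lemma:partition} to the group generated by the
commuting involutions $j:(x,\rho)\mapsto(-x,-\rho)$ and $j':w\mapsto-w$. The
quotient by $j'$ is rational, and $jj'=\iota j\iota$. So it suffices to consider
$Z/\langle j\rangle$. In the invariants $\tau$, $\eta=1/x^2$, $W=w/x^4$ and
$\rho'=\rho/x$ it is given by
$$W^2=\eta^4+\eta+\tau^2(1-\tau)^2\rho'^5.$$
This is $V_5(R_1)$ for the rational elliptic surface $R_1$ given by
$W^2=\eta^4+\eta+T$. The surface $R_1$ has a section at $\eta=\infty$, and its
Weierstrass form is $\mathsf{y}^2=\mathsf{x}^3-4T\mathsf{x}+1$. Its fibre at $0$
is smooth, and its fibre at $\infty$ has type $\mathrm{III}^*$. So $V_5(R_1)$ is
$3$-trivial by Corollary~\ref{corollary:unirational}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
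For $p\ge5$ the threefold $X$ is $p$-trivial by Lemma~\ref{lemma:large-p}. Let
$p=2$ or $p=3$. Each of the six quotients listed in~\eqref{equation:six} is
rational or birational to $Y$ or $Z$. All of them are $p$-trivial by
Lemmas~\ref{lemma:Y} and~\ref{lemma:Z}, so $X$ is $p$-trivial by
Lemma~\ref{lemma:partition}. Hence $A_0(X_F)=0$ for every field $F\supset\C$.
\end{proof}

\section{Some quartic threefolds}\label{section:quartics}

\begin{example}\label{example:quartic}
Let $Q\subset\P^4$ be the quartic $x_0y_0^3+x_1y_1^3+c=0$, where
$$c=z(x_0^3+x_1^3)+z^4+az^2x_0x_1+bx_0^2x_1^2.$$
At a singular point of $Q$ we have $x_0y_0=x_1y_1=0$ and
$c=\partial c/\partial z=0$. If $x_0x_1=0$, these equations give $x_0=x_1=z=0$,
and $Q$ is smooth along that line. It follows that $Q$ is smooth if and only if
the plane quartic $c=0$ is smooth. This forces $b\neq0$, and it holds, for
instance, for $(a,b)=(0,1)$.
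\end{example}

\begin{proof}[Proof of Theorem~\ref{theorem:quartic}]
The torsion order of $Q$ divides $24$, so it suffices to show that $Q$ is
$2$-trivial. Put $z=1$ and $s_i=y_i^3$, so that $x_0s_0+x_1s_1+c=0$.

Apply Lemma~\ref{lemma:partition} to the group $\mu_3\times\mu_3$ acting on $y_0$
and $y_1$. The four quotients correspond to the cube roots of $s_0$, $s_1$,
$s_1/s_0$ and $s_0s_1$. The first three are rational, as in
section~\ref{section:diagonal}. For the last one write $x_0s_0=-c\tau$ and
$x_1s_1=-c(1-\tau)$, and put $u=x_0x_1$. Then $s_0s_1=c^2\tau(1-\tau)/u$. The
square of this element equals
$$\varphi=\frac{c}{u^2\tau(1-\tau)}$$
up to a cube. So the last quotient has function field
$\C(x_0,x_1,\tau)(\sqrt[3]{\varphi})$.

Put $v=x_0^3$ and $P=1+au+bu^2$. Then $c=P+v+u^3/v$, and the field above equals
$\C(u,v,\tau)(\sqrt[3]{v},\sqrt[3]{\varphi})$. Apply Lemma~\ref{lemma:partition}
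again, now to its Galois group over $\C(u,v,\tau)$. The four quotients correspond
to the cube roots of $v$, $\varphi$, $v\varphi$ and $\varphi/v$. The first is
rational, and the last two are interchanged by $v\mapsto u^3/v$. So we are left
with the threefolds $V_3(R)$ for the two fibrations of the $(u,v)$-plane given by
$T=c/u^2$ and $T=vc/u^2$. Completing the square in $v$, we write their fibres as
$$W^2=(P-Tu^2)^2-4u^3\qquad\text{and}\qquad W^2=P^2-4u^3+4Tu^2.$$

Both are rational elliptic surfaces with the section $(u,W)=(0,1)$. Their common
fibre $W^2=P^2-4u^3$ at $T=0$ is smooth, because a multiple root of $P^2-4u^3$
would give a singular point of the curve $c=0$.

For the first surface substitute $v=-\mathsf{x}u^2$ in the equation $c=Tu^2$, and
complete the square in $u$. This gives
$$\mathsf{y}^2=4\mathsf{x}^3+(a^2-4b+4T)\mathsf{x}^2-2a\mathsf{x}+1.$$
The invariants $c_4$, $c_6$ and the discriminant have degrees $2$, $3$ and $3$ in
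$T$. So the fibre at $\infty$ has type $\mathrm{I}_3^*$.

For the second surface only the middle coefficient of the quartic in $u$ depends
on $T$, and the extreme coefficients $1$ and $b^2$ are nonzero. So $c_4$, $c_6$
and the discriminant have degrees $2$, $3$ and $4$ in $T$, and the fibre at
$\infty$ has type $\mathrm{I}_2^*$.

Thus both surfaces are $3$-admissible, and Corollary~\ref{corollary:unirational}
completes the proof.
\end{proof}

\begin{remark}
The argument above says nothing at the prime $3$, and we do not know whether some
smooth quartic threefold has a decomposition of the diagonal. We also do not know
whether the sextic double solid of Theorem~\ref{maintheorem} is stably rational.
\end{remark}

\end{document}
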